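# The tautological Chow ring of the generic Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all relations among tautological cycles, modulo rational equivalence, on the Jacobian of a very general pointed curve of any genus $g$. The tautological ring is dual to the space of differential polynomials of weight $g$ in two functions. We determine exactly which tautological classes survive in Saito's higher Griffiths groups. We also prove the dimension conjecture of van der Geer and Kouvidakis.

## 1. Introduction

Chow groups and cohomology have rational coefficients. Let $g\ge2$, let $(C,x_0)$ be the generic pointed curve over $\mathbb K=\mathbb C(\mathcal M_{g,1})$, and let $J$ be its Jacobian. The ring $CH(J)$ embeds in $CH(J_{\overline{\mathbb K}})$. The latter is the Chow ring of the Jacobian of a very general complex pointed curve [Vi, Lemma 2.1].

Write $CH^i=\bigoplus_j CH^i_{(j)}$ for Beauville's decomposition, in which $[N]^*$ acts on $CH^i_{(j)}$ by $N^{2i-j}$. Embed $C$ in $J$ using $x_0$, and write $[C]=\sum_s C_{(s)}$. The *tautological ring* $\mathcal T\subset CH(J)$ is the smallest $\mathbb Q$-subalgebra that contains $[C]$ and is stable under the Pontryagin product and all $[N]^*$.

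### Previous results

Let $\ell$ be the class of the universal line bundle on $C\times J$, rigidified along $x_0$, and let $\pi$ be the projection to $J$. Put
$$p_n=-\frac{\pi_*(\ell^{n+1})}{(n+1)!}\in CH^n_{(n-1)},\qquad q_n=\frac{\pi_*\big(\ell^n\cdot(\tfrac12K_C+x_0)\big)}{n!}\in CH^n_{(n)}.$$
Then $p_1=\theta$ is the polarization, $q_0=g$, and $\pm p_{s+1}$ is the Fourier transform of $C_{(s)}$. Our $p_n$ differ from Polishchuk's by a sign. Let $R=\mathbb Q[p_n,q_n:n\ge1]$ be the abstract polynomial ring, with the corresponding bigrading.

**Theorem (Polishchuk [P07, Theorem 0.2]).** *The classes $p_n,q_n$ generate $\mathcal T$. Pontryagin product with $C_{(0)}$ acts on polynomials in them by the operator*
$$D=\sum_{n\ge1}q_{n-1}\partial_{p_n}-\frac12\sum_{m,n\ge1}\binom{m+n}{n}p_{m+n-1}\partial_{p_m}\partial_{p_n}-\sum_{m,n\ge1}\binom{m+n-1}{n}q_{m+n-1}\partial_{q_m}\partial_{p_n}.$$

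Classes of codimension greater than $g$ vanish. Hence
$$\mathfrak I_g=\sum_{k\ge0}D^k(R^{>g})$$
consists of relations. Polishchuk conjectured that, modulo algebraic equivalence, this procedure gives all relations on the generic Jacobian [P05]. Yin asked the analogous question for rational equivalence on the universal Jacobian [Y2].

The known nonvanishing results concern particular classes.

- Modulo algebraic equivalence, $C_{(1)}\neq0$ for $g\ge3$ (Ceresa [Ce]), $C_{(2)}\ne0$ for $g\ge11$ (Fakhruddin [Fa]), and $C_{(s)}\ne0$ for $g>s(s+3)/2$ (Voisin [Vo]). The range expected after Colombo and van Geemen is $g\ge2s+1$; see [Vo].
- In Saito's higher Griffiths groups, Ikeda [Ik] detected $C_{(s)}$ for plane curves, whose genus is at least quadratic in $s$. Pirola and Rizzi [PR] detected $C_{(2)}$ for general curves of genus $g\ge16$ and some curves of genus $g\ge10$.
- Modulo rational equivalence, the Faber–Pandharipande cycle is nonzero for $g\ge4$ (Green–Griffiths [GG], Yin [Y1]). Moonen and Yin [MY] obtained sharp vanishing results for modified diagonals of pointed curves. For the embedding $C^\xi$ based at $\xi=K_C/(2g-2)$, Lagarde, Moakher, Porzio, Rawson and Trejos Suárez [L+] showed that $C^\xi_{(2)}\neq0$ exactly when $g\ge4$.

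### New results

Let $\mathcal B=\mathbb Q[x,y,x',y',x'',y'',\dots]$, with derivation $d$. Give $x^{(k)}$ and $y^{(k)}$ weight $k+1$, and let $\mathcal B_g$ be the part of weight $g$.

**Theorem A.** *Polishchuk's relations are complete: $\mathcal T=R/\mathfrak I_g$. There is a perfect pairing $\mathcal B_g\times\mathcal T\to\mathbb Q$.*

*The dimension of $\mathcal T^i_{(j)}$ is the number of pairs of partitions $(\lambda,\mu)$ with $|\lambda|+|\mu|=j$ having at most $g-i$ and $i-j$ parts respectively. In particular, $\dim\mathcal T$ is the coefficient of $t^g$ in $\prod_{k\ge1}(1-t^k)^{-2}$.*

**Corollary.** *For $s\ge1$, one has $C^\xi_{(s)}\ne0$ if and only if $g\ge s+2$.*

The next theorem answers the question studied by Ikeda and by Pirola and Rizzi for every tautological class. The groups $\mathrm{Griff}^{r,\nu}$ are recalled in §6.

**Theorem B.** *Let $\nu\ge1$.*

1. *A class in $\mathcal T^r_{(\nu)}$ vanishes in $\mathrm{Griff}^{r,\nu}(J_{\overline{\mathbb K}})$ if and only if it is a polynomial in $\theta,q_1,q_2,\dots$. In particular, $C_{(\nu)}$ is nonzero in $\mathrm{Griff}^{g-1,\nu}$ if and only if $g\ge\nu+2$.*
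2. *If $g\ge2\nu+1$, then $(C+a)_{(\nu)}$ is nonzero in $\mathrm{Griff}^{g-1,\nu}$ for every $a\in J(\overline{\mathbb K})$. For $\nu=2$, the bound $g\ge5$ is sharp.*

**Theorem C.** *There is a homomorphism of bigraded rings $\rho:CH(J)\to\mathcal T$ that is the identity on $\mathcal T$.*

Polishchuk's candidate for the tautological ring modulo algebraic equivalence is $\mathcal R_g=\mathbb Q[p_1,p_2,\dots]/I_g$. Here $I_g=\bigcap_k\operatorname{im}\overline D^{\,k}$, where $\overline D$ is induced by $D$ modulo the ideal $(q)=(q_1,q_2,\dots)$; see [P05, Introduction].

Let $\mathcal N\subset CH(J_{\overline{\mathbb K}})$ be the span of the products $\alpha_1\cdots\alpha_k\,z$ with $k\ge1$, $\alpha_i\in\mathrm{Pic}^0(J_{\overline{\mathbb K}})$ and $z\in CH(J)$. These classes are algebraically trivial.

**Theorem D.**

1. *The dimension of $(\mathcal R_g)^i_{(j)}$ is the number of partitions of $i$ into $i-j$ parts, each at most $g+1-i$. Hence $\dim\mathcal R_g$ is the number of partitions of $g+1$.*
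2. *The kernel of $\mathbb Q[p_1,p_2,\dots]\to CH(J_{\overline{\mathbb K}})/\mathcal N$ is exactly $I_g$. In particular, $p_{s+1}\notin\mathcal N$ if and only if $g\ge2s+1$.*

Part 1 was conjectured by van der Geer and Kouvidakis, who checked it for $g\le25$; see [Mo, §2].

**What is not proved.** I do not show that every algebraically trivial tautological class lies in $\mathcal N$. By Theorem D, that statement is equivalent to Polishchuk's conjecture modulo algebraic equivalence. That conjecture and the Colombo–van Geemen conjecture are not settled here.

**Method.** We specialize to a chain of $g$ elliptic curves with moving nodes. Adding one elliptic curve acts on linear forms on $R$ in three ways, and these turn out to be the operators $x$, $y$ and $d$ on $\mathcal B$. The idea of detecting Chow classes on families of curves of compact type appears in [Y1].

## 2. Polishchuk's relations and differential polynomials

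On $\mathcal B[x^{-1}]$, put $\partial=x^{-1}d$ and
$$P_n=\partial^{n-1}(y/x),\qquad Q_n=\partial^{n-1}(x'/x^2)\qquad(n\ge1).$$
These elements have weight $0$. The change of variables is triangular, so $\mathcal B[x^{-1}]=\mathbb Q[x^{\pm1},P,Q]$. Its part of weight $g$ is $x^g\mathbb Q[P,Q]$. We identify this part with the graded dual of $R$ by
$$\langle x^g\phi(P,Q),f\rangle=\big(\phi(\partial_p,\partial_q)f\big)(0).$$

The *$x$-degree* is the total degree in $x,x',\dots$, and the *$y$-degree* is defined likewise. The dual of $R^i_{(j)}$ is the subspace of $x$-degree $g-i$ and $y$-degree $i-j$.

Under this pairing, multiplication by $P_n$ is transpose to $\partial_{p_n}$, and $\partial_{P_n}$ is transpose to multiplication by $p_n$. The same holds for $Q_n$ and $q_n$. Since $y=xP_1$ and $\partial x=xQ_1$, any $\Phi$ of weight $h$ satisfies
$$\langle x\Phi,f\rangle=\langle\Phi,f\rangle,\qquad\langle y\Phi,f\rangle=\langle\Phi,\partial_{p_1}f\rangle,\qquad\langle d\Phi,f\rangle=\langle\Phi,T_hf\rangle,\tag{1}$$
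where
$$T_h=h\,\partial_{q_1}+\sum_{n\ge1}(p_n\partial_{p_{n+1}}+q_n\partial_{q_{n+1}}).$$

Let $\delta$ be the derivation with $\delta x^{(k)}=y^{(k)}$ and $\delta y^{(k)}=0$.

**Lemma 1.** *In weight $g$, the operator $\delta$ is the transpose of $D$.*

*Proof.* Direct calculation gives
$$\delta x=xP_1,\qquad \delta P_1=-P_1^2,\qquad \delta Q_1=P_2-P_1Q_1,\qquad [\delta,\partial]=-P_1\partial.$$
Induction and Pascal's rule then give
$$\delta P_k=-\frac12\sum_{n=1}^{k}\binom{k+1}{n}P_nP_{k+1-n},\qquad \delta Q_k=P_{k+1}-\sum_{n=1}^k\binom knP_nQ_{k+1-n}.$$
Together with $\delta x^g=gP_1x^g$, these are the transposes of the terms of $D$. ∎

**Lemma 2.** *An element of $\mathcal B[x^{-1}]$ is killed by a power of $\delta$ if and only if it lies in $\mathcal B$. Consequently $\mathfrak I_g^\perp=\mathcal B_g$.*

*Proof.* The operator $\delta$ lowers the $x$-degree by one, so it is locally nilpotent on $\mathcal B$. If $r>0$ and $\phi\in\mathcal B$ is not divisible by $x$, then
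$$\delta(\phi/x^r)=(x\,\delta\phi-ry\phi)/x^{r+1}$$
has a pole of order exactly $r+1$. This proves the first statement.

By Lemma 1, $\Phi$ annihilates $\mathfrak I_g$ exactly when no $\delta^k\Phi$ has a component of negative $x$-degree. This holds for $\Phi\in\mathcal B_g$. Conversely, it forces $\delta^k\Phi=0$ for large $k$, so $\Phi\in\mathcal B_g$. ∎

All these spaces are bigraded with finite-dimensional pieces. Thus $\mathcal B_g$ and $R/\mathfrak I_g$ are dual.

## 3. Chains of elliptic curves and the proof of Theorem A

Let $\mathcal J_g\to\mathcal M^{ct}_{g,1}$ be the universal Jacobian over the stack of pointed curves of compact type. It is an abelian scheme.

Fix pairwise non-isogenous elliptic curves $E_1,\dots,E_g$ without complex multiplication. Put
$$S=E_1\times\dots\times E_{g-1},\qquad A=\widehat E_1\times\dots\times\widehat E_g.$$
For $u\in S$, glue $u_i\in E_i$ to the origin of $E_{i+1}$, and mark the origin of $E_1$. When $u_i=0$, the two colliding points move to a rational component, as in $\overline{\mathcal M}_{1,2}$. This defines a morphism $S\to\mathcal M_{g,1}^{ct}$, along which $\mathcal J_g$ pulls back to $S\times A$.

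On $E_i\times\widehat E_i$, let $\sigma_i$ and $\theta_i$ be the pullbacks of the point classes of the two factors. Let $\epsilon_i$ be the class of the Poincaré bundle. They satisfy
$$\sigma_i^2=\theta_i^2=\sigma_i\epsilon_i=\theta_i\epsilon_i=0,\qquad\epsilon_i^2=-2\sigma_i\theta_i.$$
Set $\sigma_g=\epsilon_g=0$. The Hodge group of $\prod E_i$ is $\mathrm{SL}_2^g$, so these classes generate the ring of Hodge classes of $S\times A$. The quotient of that ring by the $\sigma_i$ is
$$\mathcal E=\Big(\bigotimes_{i=1}^g\mathbb Q[\theta_i,\epsilon_i]/(\theta_i,\epsilon_i)^2\Big)\Big/(\epsilon_g).$$

**Lemma 3.** *Extending a cycle to $\mathcal J_g$, pulling it back to $S\times A$, and taking its class in $\mathcal E$ gives a well-defined ring homomorphism $\operatorname{sp}:CH(J)\to\mathcal E$.*

*Proof.* A class that vanishes on the generic fibre of $\mathcal J_g$ vanishes on every geometric fibre, by specialization. Its pullback to $S\times A$ is therefore supported over a divisor of $S$.

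Such a class has zero component in $H^{0,*}(S)\otimes H^*(A,\mathbb C)$. The projection to this component kills the $\sigma_i$ and is injective on $\mathcal E$. So the class is zero in $\mathcal E$. ∎

The proof also shows that $\operatorname{sp}$ can be computed over the generic point of $S$. Put $m_i=\epsilon_1+\dots+\epsilon_{i-1}$.

The definitions of $p_n$ and $q_n$ extend to curves of compact type, using the dualizing sheaf and the universal bundle of multidegree zero. On the component $E_i$ we have $\ell=\ell_i+m_i$, where $\ell_i$ is the Poincaré class of that component. The only nonzero pushforward of a power of $\ell_i$ is $\pi_*\ell_i^2=-2\theta_i$. The cycle $\frac12K_C+x_0$ is the sum of the nodes and the marked point, that is, the sum of the $g$ origins. Hence
$$\operatorname{sp}(p_n)=\sum_{i=1}^g\theta_i\frac{m_i^{n-1}}{(n-1)!},\qquad\operatorname{sp}(q_n)=\sum_{i=1}^g\frac{m_i^n}{n!}.\tag{2}$$

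Let $w=w_1\cdots w_g$ be a word in the letters $x,y,d$, with $w_g\neq d$. Viewing the letters as operators on $\mathcal B$, put
$$\Phi_w=w_1\cdots w_g(1)\in\mathcal B_g.$$
Let $e_w\in\mathcal E$ be the product whose $i$-th factor is $1$, $\theta_i$ or $\epsilon_i$ according as $w_i$ is $x$, $y$ or $d$. The $e_w$ form a basis of $\mathcal E$.

**Proposition 4.** *The $\Phi_w$ span $\mathcal B_g$, and every $f\in R$ satisfies*
$$\operatorname{sp}f(p,q)=\sum_w\langle\Phi_w,f\rangle\,e_w.$$

*Proof.* The span of the $\Phi_w$, over words of all lengths, contains $1$ and is stable under $x$, $y$ and $d$. It is therefore stable under multiplication by $x^{(k)}=(\operatorname{ad}d)^kx$, and likewise by $y^{(k)}$. So it equals $\mathcal B$.

We prove the formula by induction on the length of the chain, starting from the empty chain. Let $\bar p_n,\bar q_n$ be the expressions (2) for the chain $E_2,\dots,E_g$, with $\bar q_0=g-1$. Then
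$$\operatorname{sp}(p_1)=\bar p_1+\theta_1,\qquad\operatorname{sp}(p_{n+1})=\bar p_{n+1}+\epsilon_1\bar p_n,\qquad\operatorname{sp}(q_n)=\bar q_n+\epsilon_1\bar q_{n-1}\qquad(n\ge1).$$
Since $(\theta_1,\epsilon_1)^2=0$, Taylor's formula gives
$$\operatorname{sp}f(p,q)=f(\bar p,\bar q)+\theta_1\,(\partial_{p_1}f)(\bar p,\bar q)+\epsilon_1\,(T_{g-1}f)(\bar p,\bar q).$$
Now apply the induction hypothesis and (1). ∎

*Proof of Theorem A.* Suppose $f(p,q)=0$ in $CH(J)$. By Proposition 4, $f$ annihilates $\mathcal B_g$. By Lemma 2, $f\in\mathfrak I_g$.

Thus $\mathcal T^i_{(j)}$ is dual to the span of the monomials
$$x^{(\lambda_1)}\cdots x^{(\lambda_{g-i})}\,y^{(\mu_1)}\cdots y^{(\mu_{i-j})},\qquad|\lambda|+|\mu|=j,$$
where zero parts are allowed. This gives the dimensions. ∎

*Proof of the Corollary.* The Fourier transform turns a translation into multiplication by $e^\alpha$, for some $\alpha\in\mathrm{Pic}^0$. So the transform of the $s$-th component of a translate of $C$ is, up to sign,
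$$p^\alpha_{s+1}=\sum_{k=0}^s\frac{\alpha^k}{k!}\,p_{s+1-k}.\tag{3}$$
For $C^\xi$ we have $\alpha=-\pi_*(\ell\cdot\xi)=-q_1/(g-1)$. By (2),
$$\operatorname{sp}(p^\alpha_{s+1})=\frac1{s!}\sum_{i=1}^g\theta_i\Big(\sum_{b<i}\frac{b-1}{g-1}\epsilon_b-\sum_{b>i}\frac{g-b}{g-1}\epsilon_b\Big)^s.\tag{4}$$
Only $\epsilon_2,\dots,\epsilon_{g-1}$ occur, and all of them occur for $i=1$. So (4) is nonzero exactly when $s\le g-2$. Finally, $\operatorname{sp}$ is injective on $\mathcal T$ by the proof of Theorem A. ∎

## 4. Proof of Theorem C

We show that $\operatorname{sp}(CH(J))=\operatorname{sp}(\mathcal T)$. To do so, we make
$$\mathcal H=\bigoplus_{g\ge1}H_{\mathrm{even}}(\mathcal J_g,\mathbb Q)$$
into a differential algebra without unit.

**The product.** Attach two pointed curves to a three-pointed rational curve, and mark the third point. This gives maps $\mathcal J_g\times\mathcal J_h\to\mathcal J_{g+h}$, and hence a commutative product on $\mathcal H$. The product is associative because $\overline{\mathcal M}_{0,4}$ is connected.

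**The derivation.** Let $E$ be an elliptic curve. Attach a pointed curve at $u\in E$ and mark the origin of $E$. This gives a map
$$\gamma:E\times\widehat E\times\mathcal J_g\to\mathcal J_{g+1}.$$
Let $\kappa\in H_1(E)\otimes H_1(\widehat E)$ be Poincaré dual to $-\epsilon/2$. It pairs to $1$ with $\epsilon$, and to $0$ with $\sigma$ and $\theta$. Define $dc=\gamma_*(\kappa\times c)$. This is independent of $E$, since $\mathcal M_{1,1}$ is connected.

To check the Leibniz rule, let $Z$ be the fibre of $\overline{\mathcal M}_{1,3}\to\overline{\mathcal M}_{1,1}$ over $E$. It is the blow-up of $E^2$ at the origin. Attaching curves at the two moving points $u_1,u_2$ gives a map
$$Z\times\widehat E\times\mathcal J_g\times\mathcal J_h\to\mathcal J_{g+h+1}.$$
Embed $E$ in $Z$ as the strict transform of $\{u_1=u_2\}$, of $\{u_2=0\}$, or of $\{u_1=0\}$. The corresponding images of $\kappa\times c_1\times c_2$ are $d(c_1c_2)$, $(dc_1)c_2$ and $c_1(dc_2)$.

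As maps $H_1(E)\to H_1(Z)=H_1(E)^2$, the first embedding is the sum of the other two. Hence $d(c_1c_2)=(dc_1)c_2+c_1(dc_2)$.

**Conclusion.** The algebra $\bigoplus_{g\ge1}\mathcal B_g$ is the free commutative differential algebra without unit on $x$ and $y$. So there is a homomorphism $\tau$ from it to $\mathcal H$ that sends $x$ to a point of $\mathcal J_1$ and $y$ to a fibre of $\mathcal J_1$.

By construction, $\tau(\Phi_w)$ is the pushforward of a product class on $S\times A$. Its $i$-th factor is a point, $[\widehat E_i]$ or $\kappa$ according as $w_i$ is $x$, $y$ or $d$; in the first two cases take $u_i=0$. Pairing a Hodge class with this product class extracts its coefficient of $e_w$ in $\mathcal E$. Thus, if $\tilde z$ extends $z\in CH(J)$,
$$\operatorname{sp}(z)=\sum_w\langle[\tilde z],\tau(\Phi_w)\rangle\,e_w.$$

By Theorem A, the linear form $\Phi\mapsto\langle[\tilde z],\tau(\Phi)\rangle$ on $\mathcal B_g$ is given by an element of $\mathcal T$. By Proposition 4, that element has the same specialization as $z$. We may therefore define
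$$\rho=(\operatorname{sp}|_{\mathcal T})^{-1}\circ\operatorname{sp}.$$
This ring homomorphism preserves codimension and commutes with $[N]^*$. So it preserves the bigrading. ∎

## 5. Proof of Theorem D

The annihilator of $(q)\subset R$ is $x^g\mathbb Q[P]$. By Lemmas 1 and 2,
$$I_g^\perp=x^g\mathbb Q[P]\cap\bigcup_k\ker\delta^k=x^g\mathbb Q[P]\cap\mathcal B_g.\tag{5}$$
Together with Theorem A, this gives $\mathcal R_g=\mathcal T/(q)$.

### Proof of part 2

Each $q_n$ with $n\ge1$ is a linear combination of $n$-th powers of classes in $\mathrm{Pic}^0$. So $(q)\subset\mathcal N\cap\mathcal T$.

Conversely, let $z\in\mathcal N\cap\mathcal T$. Write $z=\sum c_lz_l$, where $z_l\in CH(J)$ and $c_l$ is a product of $k_l\ge1$ classes in $\mathrm{Pic}^0$. After averaging over a finite Galois extension of $\mathbb K$, we may assume instead that $c_l\in CH^{k_l}_{(k_l)}(J)$. Then
$$z=\rho(z)=\sum\rho(c_l)\rho(z_l).$$
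Each $\rho(c_l)$ lies in $\mathcal T^{k_l}_{(k_l)}$, which is spanned by nonconstant monomials in the $q_n$. Hence $\mathcal N\cap\mathcal T=(q)$, and the kernel is $I_g$.

For $g\ge2s+1$, the element $x^gP_{s+1}$ is a polynomial, and it pairs to $1$ with $p_{s+1}$. So $p_{s+1}\notin I_g$. For $g\le2s$ one has $p_{s+1}\in I_g$, by [P05, Corollary 0.2 and its proof]. ∎

### Proof of part 1

Regard $\mathcal B$ as the ring of functions on pairs of formal one-forms $(x(z)dz,\,y(z)dz)$, where $x(z)=\sum x^{(k)}z^k/k!$ and similarly for $y$. Let $G$ be the group of substitutions $z\mapsto z+O(z^2)$.

If $X,Y$ are primitives of the two forms, then $P_n$ is the value of $d^nY/dX^n$ at $z=0$. So $x$ and the $P_n$ are $G$-invariant. Every orbit with $x\ne0$ meets the locus where $x(z)$ is constant, which is the locus where all $Q_n$ vanish. Hence
$$\mathcal B[x^{-1}]^G=\mathbb Q[x^{\pm1},P].$$
By (5), $\mathcal R_g$ is dual to $\mathcal B_g^G$. This is the space of Demailly's invariant jet differentials of weight $g$ in two variables.

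Put $a=i-j$, $b=g-i$ and $n=a+b$. The part of $\mathcal B$ of $y$-degree $a$ and $x$-degree $b$ is the graded dual of $\mathbb Q[z_1,\dots,z_n]^{S_a\times S_b}$. Weight $g$ corresponds to polynomial degree $j$. The Lie algebra of $G$ acts on these polynomials by
$$L_kh=\sum_{l=1}^n\partial_l(z_l^{k+1}h)\qquad(k\ge1).$$
Therefore $(\mathcal R_g)^i_{(j)}$ is the degree $j$ part of $H_n^{S_a\times S_b}$, where
$$H_n=\mathbb Q[z_1,\dots,z_n]\Big/\sum_{k\ge1}\operatorname{im}L_k.$$

**Proposition 5.** *The graded $S_n$-character of $H_n$ is $\prod_{k=1}^n(1-t^k)$ times that of $\mathbb Q[z_1,\dots,z_n]$.*

This is Wood's rational hit conjecture, recently proved by Dotsenko [Do] using logarithmic de Rham complexes. For completeness we give a short proof that uses the same kind of complex.

*Proof.* Introduce a parameter $z_{n+1}$. For $0\le m\le n$, put
$$\mathcal O_m=\mathbb Q[z_{m+1},\dots,z_{n+1}],\qquad f_m(z)=z\prod_{l=m+1}^{n+1}(z-z_l).$$
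For $f\in\mathcal O_0[z]$, let $v_f=\sum_{l\le n}f(z_l)\partial_l$. Write $v_m=v_{f_m}$ and $\mathfrak D_m=\bigoplus_{1\le k\le m}\mathcal O_0v_k$.

The module $\mathfrak D_n$ consists of all $v_f$ with $f_n\mid f$. It is closed under brackets, and it has the $S_n$-invariant basis $v_{z^kf_n}$, $0\le k<n$. The submodule $\mathfrak D_m$ consists of the fields in $\mathfrak D_n$ that kill $z_{m+1},\dots,z_n$. Since $v_m(z_m)\in\mathcal O_{m-1}$, it follows that $[v_m,\mathfrak D_{m-1}]\subset\mathfrak D_{m-1}$.

Let $\mathcal C(m)$ be the space of forms obtained by contracting $dz_1\cdots dz_n$ with $\bigwedge^\bullet\mathfrak D_m$. By induction and Cartan's formula, $\mathcal C(m)$ is a subcomplex of the de Rham complex over $\mathbb Q[z_{n+1}]$, and it is the cone of the Lie derivative $\mathcal L_{v_m}$ on $\mathcal C(m-1)$. Its top cohomology is
$$M_m=\mathcal O_0/\operatorname{div}\mathfrak D_m=M_{m-1}/\mathcal L_{v_m}M_{m-1}.$$

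*Claim.* The operator $\mathcal L=\mathcal L_{v_m}$ is injective on $M_{m-1}$, and $M_m$ is free over $\mathcal O_m$ of rank $n!/(n-m)!$.

We argue by induction, starting from $M_0=\mathcal O_0$. Put $r=n-m+1$, so that $M_{m-1}$ is free of rank $N=n!/r!$. Substitute $z_m=t$, and $z_l=ls$ for $l>m$. This turns $M_{m-1}$ into a free $\mathbb Q[s,t]$-module $M$ of rank $N$.

For real $0<t<s$, the hyperplanes $z_k=z_l$ ($k<m$, $k\ne l$) cut the cube $(0,z_{n+1})^{m-1}$ into $N$ chambers. Our vector fields are tangent to the walls. By Stokes' theorem, integration over a chamber defines a $\mathbb Q[s,t]$-linear map $I:M\to\mathbb Q[s,t]$ satisfying
$$I(\mathcal Lu)=\partial_t\big(f_m(t)\,I(u)\big).\tag{6}$$
These $N$ maps are linearly independent, because the chambers are disjoint and polynomials are dense in the continuous functions on the closed cube.

The linear forms satisfying (6) make up a saturated $\mathbb Q[s]$-submodule of $M^\vee$, which is free of rank at least $N$. Reducing modulo $s$ gives $N$ linear forms on $\overline M=M/sM$ that are independent over $\mathbb Q$ and satisfy
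$$I(\mathcal Lu)=\partial_t\big(t^{r+1}I(u)\big).$$
In a basis of $\overline M$, this is a first-order linear differential system of size $N$. Its solutions, being independent over $\mathbb Q$, are independent over $\mathbb Q(t)$. So they separate the elements of $\overline M$.

If $\mathcal Lu=0$ in $\overline M$, then each $t^{r+1}I(u)$ is constant. Hence each $I(u)$ is zero, and $u=0$. Thus $\mathcal L$ is injective on $\overline M$. It has degree $r$, so its cokernel has dimension $rN$.

Now $\mathcal L$ is a homogeneous endomorphism of the graded free $\mathcal O_m$-module $M_{m-1}$, and it is injective modulo the irrelevant ideal. By the graded Nakayama lemma, it is injective with free cokernel of rank $rN$. This proves the claim.

It follows that $\mathcal C(n)$ resolves $M_n$, and that all modules involved are free over $\mathbb Q[z_{n+1}]$. Setting $z_{n+1}=0$ gives an $S_n$-equivariant resolution of $H_n$ by
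$$\mathbb Q[z_1,\dots,z_n]\otimes\textstyle\bigwedge^\bullet\langle L_1,\dots,L_n\rangle,\qquad\deg L_k=k.$$
Its Euler characteristic is the stated character. ∎

By Proposition 5, the Hilbert series of $H_n^{S_a\times S_b}$ is
$$\frac{\prod_{k=1}^{a+b}(1-t^k)}{\prod_{k=1}^a(1-t^k)\prod_{k=1}^b(1-t^k)}.$$
The coefficient of $t^j$ counts partitions of $j$ in an $a\times b$ box. Adding $1$ to each of the $a$ rows gives the count in Theorem D(1). Adding instead an outer hook of length $a+b+1$ gives, as $a,b,j$ vary, each partition of $g+1$ exactly once. ∎

## 6. Proof of Theorem B

We recall S. Saito's definitions, as in [PR, §5.1]. Let $X$ be smooth and projective over $\overline{\mathbb K}$, and let $\mathrm{Fil}$ be the Hodge filtration on de Rham cohomology. Put $F^0CH^r(X)=CH^r(X)$. The group $F^{\nu+1}CH^r(X)$ is the sum of the groups $\Gamma_*F^\nu CH^{r'}(V)$, over smooth projective $V$ and correspondences $\Gamma$ such that
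$$\Gamma_*H^{2r'-\nu}(V)\subset\mathrm{Fil}^{r-\nu+1}H^{2r-\nu}(X).$$
The group $Z_0F^\nu$ is the sum of the groups $\Gamma_*F^\nu CH_0(V)$, over all $V$ and $\Gamma$. Finally,
$$\mathrm{Griff}^{r,\nu}=F^\nu/(F^{\nu+1}+Z_0F^\nu).$$

These subgroups are preserved by correspondences, and $CH^r_{(\nu)}\subset F^\nu$ on an abelian variety. The Fourier transform maps $CH^g_{(\nu)}$ onto $CH^\nu_{(\nu)}$. So the polynomials in $\theta$ and the $q_n$ that lie in $\mathcal T_{(\nu)}$ belong to $Z_0F^\nu$. This proves the "if" direction of part 1.

Since $\mathcal T_{(\nu)}=0$ for $\nu\ge g$, we assume $\nu<g$ from now on.

### Step 1. A real torus that detects $\mathcal T$

For $i<g$, degenerate $E_i$ to two rational curves meeting at two nodes, with one special point on each component. Degenerate $E_g$ to a nodal cubic. The resulting chain $C_0\in\overline{\mathcal M}_{g,1}$ has $3g-2$ nodes, and their plumbing parameters are local coordinates.

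Let $s_i,t_i$ be the parameters of the two nodes replacing $E_i$. Let $\mathbb T\cong(S^1)^{g-1}$ be the small torus of smooth curves on which the $|s_i|$, the products $s_it_i$, and all other coordinates have fixed, very general values. Such tori of bounding pair maps were studied by Church and Farb [CF].

Let the parameters of the separating nodes tend to zero. This moves $\mathbb T$, within $\mathcal M^{ct}_{g,1}$, to the torus in $S$ given by $E_i=\mathbb C^*/(s_it_i)^{\mathbb Z}$ and $u_i=s_i$. Hence $\mathcal J_g|_{\mathbb T}\cong\mathbb T\times A$ as a bundle of real tori.

Restriction to $\mathbb T\times A$ kills $\sigma_i$ and sends $\epsilon_i$ to $\lambda_i\eta_i$. Here the $\lambda_i$ form a basis of $H^1(\mathbb T)$, and $0\ne\eta_i\in H^1(\widehat E_i)$. This embeds $\mathcal E$ in $H^*(\mathbb T\times A)$, and the class of any $z\in\mathcal T$ there is $\operatorname{sp}(z)$.

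### Step 2. A necessary condition for vanishing

**Lemma 6.** *Let $r\ge\nu$, and let $z\in CH^r(J_{\overline{\mathbb K}})$ lie in $F^{\nu+1}+Z_0F^\nu$. Then a spread of $z$ restricts, over some finite cover $\mathbb T'$ of $\mathbb T$, to a class whose Künneth component in $H^\nu(\mathbb T')\otimes H^{2r-\nu}(A)$ lies in*
$$H^\nu(\mathbb T')\otimes\theta^{r-\nu}H^\nu(A).$$

*Proof.* The hypothesis involves finitely many varieties, cycles and correspondences. Spread them out to smooth projective families over a smooth variety $U$ that is generically finite over $\mathcal M_{g,1}$. We may assume that $U$ dominates an étale chart $Y$ of $\overline{\mathcal M}_{g,1}$ at $C_0$. Choose a smooth $\overline U\supset U$, proper over $Y$, with simple normal crossing boundary.

*Lifting the torus.* Take a monomial valuation centred at $C_0$ whose values on the equations of the $3g-2$ boundary branches are independent over $\mathbb Q$. Extend it to $\mathbb C(U)$, and let $o\in\overline U$ be its centre.

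At $o$, these equations are units times monomials in the boundary coordinates. Their values are independent, so the exponent matrix has rank $3g-2$. Hence $o$ is a closed point, and a small neighbourhood of it meets $U$ in $U_o\cong(\Delta^*)^{3g-2}$. Moreover, $\pi_1(U_o)$ has finite index in the local fundamental group at $C_0$. So a finite cover $\mathbb T'$ of $\mathbb T$ lifts, up to homotopy, to $U_o$.

*Classes in $F^k$.* Let $\varphi:\mathcal X\to U$ be one of our families. The Leray filtration $L$ on $H^{2r}(\mathcal X_{U_o})$ has graded pieces $H^k(U_o,R^{2r-k}\varphi_*\mathbb Q)$. Correspondences preserve $L$ and act on these pieces through their action on the fibres.

These groups are stalks at $o$ of direct images along $U\hookrightarrow\overline U$. We use two standard consequences of the theory of mixed Hodge modules [Sa].

- The groups carry compatible mixed Hodge structures, and a cycle class defines a morphism from $\mathbb Q(-r)$.
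- For a polarizable variation $\mathbb V$, the cohomology $H^*(U_o,\mathbb V)$ is computed by the Koszul complex of the monodromy logarithms on the unipotent part $V_{\lim}$ of the limit mixed Hodge structure. So $H^k(U_o,\mathbb V)$ is a subquotient of a sum of copies of $V_{\lim}(-k)$.

We show by induction on $k$ that those of our cycles which lie in $F^k$ have classes in $L^k$. Consider a generator $\Gamma_*v$ of $F^{k+1}CH^r$. By induction its class lies in $L^k$, with leading term in $H^k(U_o,\mathbb V)$. Here $\mathbb V=\operatorname{im}\Gamma_*$ is a direct summand that equals its own $\mathrm{Fil}^{r-k+1}$.

Then $H^k(U_o,\mathbb V)$ equals its own $\mathrm{Fil}^{r+1}$. By strictness, it receives no nonzero morphism from $\mathbb Q(-r)$. So the class lies in $L^{k+1}$.

*Classes in $Z_0F^\nu$.* It follows that $[z]\in L^\nu$, and that only $Z_0F^\nu$ contributes to its leading term. That term therefore has coefficients in subvariations $\mathbb V$ that are images of groups $H^{2\dim V-\nu}(V)$. These have Hodge level at most $\nu$.

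The monodromy of the Jacobians over $U$ is Zariski dense in $\mathrm{Sp}_{2g}$. So the Lefschetz summands $\theta^kH^m_{\mathrm{prim}}$ of $H^{2r-\nu}$ are irreducible and pairwise non-isomorphic. Such a summand has level $m$. Therefore $\mathbb V\subset\theta^{r-\nu}H^\nu$. Restricting to $\mathbb T'$ proves the lemma. ∎

### Step 3. Proof of part 1

The Lefschetz action of $\mathfrak{sl}_2$ on Chow groups is given by relative correspondences [Kü]. So the injection
$$\operatorname{sp}:\mathcal T_{(\nu)}\hookrightarrow H^\nu(\mathbb T')\otimes H^*(A)$$
is $\mathfrak{sl}_2$-equivariant.

Suppose $z\in\mathcal T^r_{(\nu)}$ vanishes in $\mathrm{Griff}^{r,\nu}$. The space $H^\nu(A)$ has weight $\nu-g$. By Lemma 6, $z$ therefore lies in the sum of the irreducible submodules of $\mathcal T_{(\nu)}$ whose lowest weight is at most $\nu-g$.

The space $\mathcal T^i_{(\nu)}$ has weight $2i-\nu-g$, and it vanishes for $i<\nu$. So those submodules are obtained from $\mathcal T^\nu_{(\nu)}$ by multiplying by powers of $\theta$. Hence $z\in\mathbb Q[\theta,q]$.

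Now let $g\ge\nu+2$. By (2), the monomials $\theta_1\epsilon_2\cdots\epsilon_{\nu+1}$ and $\theta_g\epsilon_2\cdots\epsilon_{\nu+1}$ have coefficients $0$ and $1$ in $\operatorname{sp}(p_{\nu+1})$. For an element of $\theta\,\mathbb Q[q]$, these two coefficients are equal. So $p_{\nu+1}$, and hence $C_{(\nu)}$, is nonzero in the higher Griffiths group.

If $g=\nu+1$, then $C_{(\nu)}$ lies in $\mathcal T^\nu_{(\nu)}$, so it vanishes there. ∎

### Step 4. Proof of part 2

Let $g\ge2\nu+1$, and suppose that a class $p^\alpha_{\nu+1}$ as in (3) vanishes in the higher Griffiths group. Include the rigidified line bundle $\alpha$ among the data spread out in Lemma 6. Its class lies in $H^1(\mathbb T')\otimes H^1(A)$. By (2) and the lemma,
$$\frac1{\nu!}\sum_{i=1}^g\theta_i(m_i+\alpha)^\nu=\theta\,c\qquad\text{for some }c\in H^\nu(\mathbb T')\otimes H^\nu(A).$$

Extend the $\eta_b$ to a symplectic basis of $H^1(A)$ adapted to the product. Let $\alpha_b\in H^1(\mathbb T')$ be the coefficient of $\eta_b$ in $\alpha$. For $B\subset\{2,\dots,g-1\}$ of size $\nu$ and $i\notin B$, compare the coefficients of $\theta_i\prod_{b\in B}\eta_b$. This shows that
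$$\bigwedge_{b\in B}\big(\alpha_b+\mathbf 1_{b<i}\,\lambda_b\big)\quad\text{is independent of }i\notin B.\tag{7}$$

Let $W$ be a vector space with basis $e_2,\dots,e_{g-1}$. Define $\phi,\psi:W\to H^1(\mathbb T')$ by $\phi(e_b)=\alpha_b$ and $\psi(e_b)=\alpha_b+\lambda_b$. The map $\psi-\phi$ is injective. Taking $i=1$ and $i=g$ in (7) gives $\bigwedge^\nu\phi=\bigwedge^\nu\psi$. For $\nu=1$ this is already a contradiction, so let $\nu\ge2$.

Since $\operatorname{rk}\phi+\operatorname{rk}\psi\ge g-2\ge2\nu-1$, the common exterior power is nonzero. A nonzero exterior power of a linear map determines its kernel. So $\ker\phi=\ker\psi$, and both are zero because $\psi-\phi$ is injective.

The maps $\phi$ and $\psi$ thus have the same image on each $\nu$-dimensional subspace of $W$. Since $\dim W>\nu$, every line is an intersection of such subspaces. Hence $\psi=\zeta\phi$ for a scalar $\zeta\ne1$.

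Take $B=\{2\}\cup\{4,\dots,\nu+2\}$, which is allowed because $g\ge\nu+3$. Comparing $i=1$ and $i=3$ in (7) gives $\zeta=1$. This is a contradiction.

It remains to show sharpness for $\nu=2$. Take $g=4$ and the base point $\xi$. Formulas (2) and (4) give
$$\operatorname{sp}(p_3^\alpha)=\tfrac29\,\theta\,\epsilon_2\epsilon_3=\operatorname{sp}\big(\theta\,(\tfrac23q_2-\tfrac19q_1^2)\big).$$
Since $\operatorname{sp}$ is injective on $\mathcal T$, part 1 shows that $C^\xi_{(2)}$ vanishes in $\mathrm{Griff}^{3,2}$. ∎
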